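\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\Fillvol}{\operatorname{Fillvol}}
\newcommand{\mass}[1]{{\mathbf M}(#1)}
\newcommand{\norcurr}{{\mathbf N}}
\newcommand{\intcurr}{{\mathbf I}}

\begin{document}

\title[Filling minimality in non-positive curvature]{Filling minimality for surfaces of non-positive curvature and their products}
\author{Claude}
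\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

By a classical argument of Besicovitch, a domain in $\R^n$ cannot be replaced by a manifold of smaller volume without bringing two of its boundary points closer together. In this paper we prove the same for all simply connected surfaces of non-positive curvature and for their Riemannian products. The competitor may have any topology and may even be a current in an arbitrary metric space. For surfaces this settles the non-positively curved case of the minimal filling conjecture of Burago and Ivanov. As an application we obtain a sharp inequality between volume and marked length spectrum for maps of arbitrary degree.

\subsection{Statement of the main results}
The filling volume of an integral $(n-1)$-cycle $R$ in a complete metric space $Y$ is
\begin{equation*}
 \Fillvol_Y(R):=\inf\{\mass{T}: T\in\intcurr_n(Y),\ \partial T=R\},
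\end{equation*}
and $T$ is absolutely area minimizing if $\mass{T}=\Fillvol_Y(\partial T)$. Wenger \cite{We} showed that, under local cone type inequalities, the filling volume is continuous along bounded weakly convergent sequences. He deduced that limits of such sequences of minimizers are minimizers. It is a different matter to decide whether a given current is minimizing, especially when $Y$ is as large as $\ell^\infty$. This problem goes back to Gromov \cite{Gr}. Its Riemannian form reads as follows.

\begin{defn}
A compact Riemannian manifold $D$ with boundary is a minimal filling if $\vol(N)\geq\vol(D)$ for every compact connected Riemannian manifold $N$ with $\partial N=\partial D$ and
\begin{equation}\label{eq:filling}
 d_N(x,x')\geq d_D(x,x')\qquad\text{for all }x,x'\in\partial D.
\end{equation}
\end{defn}

Burago and Ivanov \cite{BI1} conjectured that every simple manifold is a minimal filling. Here simple means that the boundary is strictly convex and that any two points are joined by a unique geodesic, which has no conjugate points. The conjecture is known for flat metrics \cite{Gr}, for negatively curved symmetric metrics by the work of Besson, Courtois and Gallot \cite{BCG}, and for small perturbations of such metrics, see for instance \cite{BI1,BI2}. In dimension two, Ivanov \cite{Iv} proved the inequality for all simple $D$ when $N$ is a disc. For orientable $N$ of higher genus, Chambers \cite{Ch} obtained it up to a factor which deteriorates with the genus. Our first result has no restriction on $N$.

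\begin{thm}\label{thm:disc}
Let $D$ be a compact simply connected Riemannian surface with strictly convex boundary and curvature $K\leq0$. Then every compact connected Riemannian surface $N$, orientable or not, with $\partial N=\partial D$ and \eqref{eq:filling} satisfies
\begin{equation*}
 \area(N)\geq\area(D).
\end{equation*}
If $K<0$ and equality holds then there is an isometry $N\to D$ which is the identity on the boundary.
\end{thm}

The inequality extends to higher dimensions and to the metric currents of Ambrosio and Kirchheim \cite{AK}. By a Hadamard surface we mean a complete simply connected Riemannian surface with $K\leq 0$.

\begin{thm}\label{thm:currents}
Let $X=X_1\times\dots\times X_r\times\R^m$ be the Riemannian product of $r\geq1$ Hadamard surfaces and a Euclidean space, and let $n=2r+m$. Let $Y$ be a complete metric space, let $T\in\norcurr_n(Y)$ be such that $\spt\partial T$ is bounded, and let $\varphi:\spt\partial T\to X$ be $1$-Lipschitz. Then the compactly supported current $S\in\norcurr_n(X)$ with $\partial S=\varphi_\#\partial T$ satisfies
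\begin{equation*}
 \mass{S}\leq\mass{T}.
\end{equation*}
Moreover, every compact connected domain with smooth boundary in $X$ is a minimal filling, non-orientable competitors included.
\end{thm}

In general $\varphi$ has no $1$-Lipschitz extension to $\spt T$. The theorem says that it encloses no more volume than it would if such an extension existed. In particular, compactly supported integral $n$-currents in $X$ are absolutely area minimizing in every complete metric space containing $X$ isometrically, see Corollary~\ref{cor:lsc}.

There is also a version for closed manifolds. For a closed curve $c$ in a Riemannian manifold $M$ let $\ell_M(c)$ be the infimal length of curves freely homotopic to $c$.

\begin{thm}\label{thm:closed}
Let $M=M_1\times\dots\times M_r$, $r\geq1$, be a Riemannian product of closed oriented surfaces of negative curvature. Let $N$ be a closed connected oriented Riemannian manifold of dimension $2r$ and $F:N\to M$ a continuous map such that $\ell_N(c)\geq\ell_M(F\circ c)$ for every closed curve $c$ in $N$. Then
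\begin{equation*}
 \vol(N)\geq|\deg F|\,\vol(M).
\end{equation*}
\end{thm}

No assumption is made on the curvature of $N$. For two negatively curved metrics on the same surface the inequality is due to Croke and Dairbekov \cite{CD}. For a metric close to a given negatively curved one, in any dimension, see Guillarmou and Lefeuvre \cite{GL}.

We point out that our proof does not work in positive curvature. In particular, it does not settle Gromov's filling area conjecture, which concerns the round hemisphere. That conjecture is known for orientable fillings of genus one \cite{BCIK}, and recent lower bounds for arbitrary genus can be found in \cite{CLZ,Zu}.

\subsection{Outline of the proof of Theorem~\ref{thm:disc}}
A geodesic $\gamma$ determines two $1$-Lipschitz coordinates on $D$, the signed distance $s_\gamma$ from $\gamma$ and the position $\tau_\gamma$ along $\gamma$. We extend both from the boundary to $1$-Lipschitz functions on $N$ and call the first extension $\sigma_\gamma$. By Besicovitch's argument, the area of the strip $\{|\sigma_\gamma|\leq t\}\subset N$ is at least about $2t$ times the length of $\gamma\cap D$. Now integrate over all $\gamma$ with respect to the Liouville measure. The theorem follows provided that no point $y\in N$ lies in more strips than a point of $D$ does, to first order in $t$.

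To achieve this we take for $\sigma_\gamma$ the mean of the largest and the smallest $1$-Lipschitz extension. This operation commutes with changes of sign and preserves inequalities between functions. Consequently, the geodesics with $\sigma_\gamma(y)=0$ intersect pairwise, although they need not pass through one point. The number of strips containing $y$ is bounded by the total angle through which this family turns. By the Gauss--Bonnet formula the total angle is at most $\pi$, which is its value for the geodesics through a point.

Two of the ingredients are taken from the literature on boundary rigidity. Averaging over the Liouville measure to compare volumes is used in \cite{Gr,Iv,BI1,CD}. The superadditivity of angles between geodesics in non-positive curvature is the basis of the rigidity theorems of Otal \cite{Ot} and Croke \cite{Cr}. What is new, to our knowledge, is the choice of the extensions $\sigma_\gamma$ together with the estimate in Proposition~\ref{prop:density}.

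\medskip

Section~\ref{sec:prelim} collects what we need about currents and geodesics. In Section~\ref{sec:families} we prove the estimate for families of intersecting geodesics. Theorems~\ref{thm:disc} and~\ref{thm:currents} are proved in Section~\ref{sec:filling}. The last section contains a semicontinuity result and the proof of Theorem~\ref{thm:closed}.

\section{Currents and geodesics}\label{sec:prelim}

\subsection{Currents in metric spaces}
We follow \cite{AK} and write $\norcurr_n(Y)$ and $\intcurr_n(Y)$ for the normal and the integral $n$-currents in a complete metric space $Y$. Every $T\in\norcurr_n(Y)$ has a finite mass measure $\|T\|$, concentrated on a separable set, with $\mass{T}=\|T\|(Y)$ and
\begin{equation}\label{eq:mass}
 |T(f,\pi_1,\dots,\pi_n)|\leq\prod_{i=1}^n\lip(\pi_i)\int_Y|f|\,d\|T\|
\end{equation}
for bounded Borel functions $f$ and Lipschitz functions $\pi_i$. Push-forwards commute with the boundary and depend only on the restriction of the map to the support. Isometric embeddings preserve mass.

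By \cite[Theorem 3.7]{AK}, every normal $n$-current in $\R^n$ is given by integration against a function $\theta\in BV(\R^n)$. Its mass measure is $|\theta|\,dx$, and its boundary vanishes only if $\theta=0$. A space $X$ as in Theorem~\ref{thm:currents} is diffeomorphic to $\R^n$. Hence every compactly supported normal $(n-1)$-cycle in $X$ bounds exactly one compactly supported normal current $S$, namely the cone over it. This current is given by an integrable function $\theta$ on $X$, and $\mass{S}=\int_X|\theta|\,d\vol$.

\begin{lem}\label{lem:push}
Let $T\in\norcurr_n(Y)$ and let $\Psi:Y\to\R^n$ have $1$-Lipschitz components. Then $\|\Psi_\#T\|(E)\leq\|T\|(\Psi^{-1}(E))$ for every Borel set $E\subset\R^n$.
\end{lem}

\begin{proof}
If $\Psi_\#T$ is given by the Borel function $\theta$ then
\begin{equation*}
 \int_E|\theta|\,dx=T\big((\chi_E\operatorname{sign}\theta)\circ\Psi,\Psi_1,\dots,\Psi_n\big),
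\end{equation*}
and \eqref{eq:mass} applies.
\end{proof}

\subsection{Pinched surfaces}
We call a Hadamard surface pinched if $-b^2\leq K\leq-\kappa^2$ for some $b,\kappa>0$. The next lemma will allow us to work with pinched surfaces only.

\begin{lem}\label{lem:pinched}
Let $(D,g)$ be a compact simply connected surface with strictly convex boundary and $K\leq0$.
\begin{enumerate}
 \item The metric $g$ is a uniform limit of metrics $g_\varepsilon\leq g$ with negative curvature and strictly convex boundary.
 \item If $K<0$ then $D$ is isometric to a convex subset of a pinched surface.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ solve $\Delta u=1$ with $u=0$ on $\partial D$. Then $u\leq0$, and $g_\varepsilon:=e^{2\varepsilon u}g$ has curvature $e^{-2\varepsilon u}(K-\varepsilon)<0$. The boundary stays strictly convex for small $\varepsilon>0$. This proves (1).

As for (2), write $g=d\rho^2+G^2dv^2$ near the boundary, where $\rho\leq0$ and $v$ is arclength on $\partial D=\{\rho=0\}$. Then $\partial_\rho^2G=-KG$, and $\partial_\rho G>0$ on $\partial D$. Extend $K$ smoothly to $\partial D\times[0,\infty)$ as a negative function which equals $-1$ for $\rho\geq1$, and extend $G$ by solving the same differential equation. The solution increases with $\rho$. We obtain a pinched surface in which $D$ is convex.
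\end{proof}

\subsection{The space of geodesics}
Let $X$ be an oriented pinched surface. By a geodesic we mean a complete unparameterized geodesic. We denote by $\G$ the space of geodesics and by $\G^+$ its double cover of oriented geodesics. Reversal of orientation is written $\gamma\mapsto\bar\gamma$.

For $\gamma\in\G^+$ let $s_\gamma$ be the signed distance from $\gamma$, positive on the left. Fix an arclength parameter on $\gamma$ and let $\tau_\gamma(x)$ be the parameter of the point nearest to $x$. The Fermi coordinates
\begin{equation*}
 \Phi_\gamma:=(s_\gamma,\tau_\gamma):X\to\R^2
\end{equation*}
form a diffeomorphism, in which the metric is $ds^2+G^2d\tau^2$ with $1\leq G\leq\cosh(bs)$. Thus $s_\gamma$ and $\tau_\gamma$ are $1$-Lipschitz and
\begin{equation}\label{eq:jacobian}
 |\det d\Phi_\gamma|\geq\frac1{\cosh(bs_\gamma)}.
\end{equation}

We write $\gamma\prec\gamma'$ if $\{s_{\gamma'}\geq0\}\subset\{s_\gamma>0\}$. Any two disjoint geodesics can be oriented so that $\gamma\prec\gamma'$. In this situation
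\begin{equation}\label{eq:nested}
 s_\gamma-s_{\gamma'}\geq\dist(\gamma,\gamma')\quad\text{and}\quad s_\gamma-s_{\gamma'}>0\qquad\text{on }X.
\end{equation}
Indeed, at a point between the two geodesics the difference is the sum of its distances from them. From any other point, a shortest segment to the farther geodesic crosses the nearer one.

Fix $x\in X$ and let $c_\alpha$, $\alpha\in\R/2\pi\Z$, be the unit speed geodesic with $c_\alpha(0)=x$ and direction angle $\alpha$. Let $\gamma_x(\alpha,p)$ be the geodesic perpendicular to $c_\alpha$ at $c_\alpha(p)$, oriented so that $c_\alpha$ crosses it from right to left. The pairs $(\alpha,p)$ are global coordinates on $\G^+$, which we call polar coordinates at $x$. Reversal corresponds to $(\alpha,p)\mapsto(\alpha+\pi,-p)$, and $|p|=\dist(x,\gamma_x(\alpha,p))$. For fixed $\alpha$ these geodesics are the level sets of $\tau_{c_\alpha}$. Therefore
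\begin{equation}\label{eq:parallel}
 \gamma_x(\alpha,p)\prec\gamma_x(\alpha,p'),\qquad\dist\big(\gamma_x(\alpha,p),\gamma_x(\alpha,p')\big)=p'-p\qquad\text{if }p<p'.
\end{equation}

Let $\lambda$ be the Liouville measure on $\G$, see \cite[Chapter 19]{Sa}. It is normalized so that the usual measure on the unit tangent bundle $SX$ is locally the product of $\lambda$ and arclength along geodesics. If the metric of $X$ in geodesic polar coordinates at $x$ is $dp^2+j^2d\alpha^2$ then $d\lambda=\partial_pj\,d\alpha\,dp$. Since $j(\alpha,0)=0$, $\partial_pj(\alpha,0)=1$ and $\partial_p^2j=-Kj$, this gives
\begin{equation}\label{eq:liouville}
 d\lambda=w\,d\alpha\,dp\quad\text{on }[0,\pi)\times\R,\qquad 1\leq w\leq\cosh(bp).
\end{equation}
In particular,
\begin{equation}\label{eq:point}
 \lambda(\{\gamma:|s_\gamma(x)|\leq t\})\geq2\pi t\qquad\text{for all }x\in X,\ t>0.
\end{equation}

\section{Families of intersecting geodesics}\label{sec:families}

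Throughout this section $X$ is an oriented pinched surface. The following definition isolates those properties of the functions $\gamma\mapsto s_\gamma(x)$ which survive the passage to a filling.

\begin{defn}\label{def:admissible}
A continuous function $\sigma:\G^+\to\R$ is admissible with constant $R$ if
\begin{enumerate}
 \item $\sigma(\bar\gamma)=-\sigma(\gamma)$ for all $\gamma$,
 \item $\sigma(\gamma)-\sigma(\gamma')$ is positive and at least $\dist(\gamma,\gamma')$ whenever $\gamma\prec\gamma'$,
 \item there is $o\in X$ such that $|\sigma(\gamma)-s_\gamma(o)|\leq R$ for all $\gamma$.
\end{enumerate}
For $t\geq0$ we set $Z_t=Z_t(\sigma):=\{\gamma\in\G:|\sigma(\gamma)|\leq t\}$.
\end{defn}

\begin{prop}\label{prop:density}
If $\sigma$ is admissible with constant $R$ then
\begin{equation}\label{eq:crude}
 \lambda(Z_t)\leq2\pi t\cosh(b(R+t))
\end{equation}
for all $t>0$, and
\begin{equation}\label{eq:sharp}
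 \limsup_{t\searrow0}\frac{\lambda(Z_t)}{2t}\leq\pi.
\end{equation}
If equality holds in \eqref{eq:sharp} then $Z_0$ is the set of all geodesics through some point.
\end{prop}

\subsection{Angles}
For distinct intersecting $\gamma,\gamma'\in\G$ let $\angle(\gamma,\gamma')\in(0,\pi)$ be the angle from $\gamma$ to $\gamma'$, measured counterclockwise. Thus $\angle(\gamma,\gamma')+\angle(\gamma',\gamma)=\pi$.

\begin{lem}\label{lem:angles}
Let $\gamma_1,\gamma_2,\gamma_3$ be distinct and pairwise intersecting, and write $a_{ij}:=\angle(\gamma_i,\gamma_j)$. Suppose that $a_{12}+a_{23}<\pi+a_{13}$. Then one of the following holds.
\begin{enumerate}
 \item The three geodesics have a common point and $a_{12}+a_{23}=a_{13}$.
 \item They bound a triangle $\Delta$ with interior angles $a_{12}$, $a_{23}$, $\pi-a_{13}$, and
 \begin{equation*}
  a_{12}+a_{23}=a_{13}+\int_\Delta K.
 \end{equation*}
\end{enumerate}
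In both cases $a_{12}+a_{23}\leq a_{13}$.
\end{lem}

\begin{proof}
The assumption says that $a_{12}+a_{23}+a_{31}<2\pi$. If there is a common point then this sum is a multiple of $\pi$ and hence equal to $\pi$. Otherwise the geodesics bound a triangle $\Delta$. According to the cyclic order of its sides, $a_{12},a_{23},a_{31}$ are either its three exterior angles or its three interior angles. By the Gauss--Bonnet formula the exterior angles add up to $2\pi-\int_\Delta K\geq2\pi$. So we are dealing with the interior angles, whose sum is $\pi+\int_\Delta K$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:density}}
We begin with an estimate in polar coordinates at an arbitrary point $x$. By \eqref{eq:parallel} and Definition~\ref{def:admissible}(2), for each $\alpha$ the set of $p$ with $|\sigma(\gamma_x(\alpha,p))|\leq t$ has diameter at most $2t$. Together with \eqref{eq:liouville} this shows that
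\begin{equation}\label{eq:box}
 \lambda\big(Z_t\cap\{\gamma_x(\alpha,p):\alpha\in J,\ |p|\leq h\}\big)\leq2t\,|J|\cosh(bh)
\end{equation}
for every interval $J$ of length $|J|\leq\pi$ and every $h>0$. All geodesics in $Z_t$ pass within distance $R+t$ of $o$. Hence $Z_t$ is compact and \eqref{eq:crude} follows.

For a compact set $C\subset Z_0$ define
\begin{equation*}
 \mu(C):=\inf_U\ \limsup_{t\searrow0}\frac{\lambda(Z_t\cap U)}{2t},
\end{equation*}
where $U$ runs over the open neighborhoods of $C$ in $\G$. The set function $\mu$ is monotone and finitely subadditive. The compact sets $Z_t$ decrease to $Z_0$, so they eventually lie in any neighborhood of $Z_0$. Thus $\mu(Z_0)$ is the left hand side of \eqref{eq:sharp}. Applying \eqref{eq:box} with slightly larger $J$ and $h$ we obtain
\begin{equation}\label{eq:local}
 \mu(C)\leq|J|\cosh(bh)\qquad\text{if }C\subset\{\gamma_x(\alpha,p):\alpha\in J,\ |p|\leq h\}.
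\end{equation}
In particular $\mu$ vanishes on sets with one element.

By Definition~\ref{def:admissible}(2) and (3), for all $x$ and $\alpha$ there is exactly one $p$ with $\gamma_x(\alpha,p)\in Z_0$. Moreover, \emph{any two geodesics in $Z_0$ intersect}. Otherwise we could orient them so that $\gamma\prec\gamma'$. Then $\sigma(\gamma)>\sigma(\gamma')$, whereas $\sigma$ vanishes on both orientations of each of them.

Fix $\eta\in Z_0$ and put $\vartheta(\gamma):=\angle(\eta,\gamma)$ for $\gamma\in Z_0\setminus\{\eta\}$. To $\eta$ itself we assign both values $0$ and $\pi$. For distinct $\gamma,\gamma'\in Z_0$ we have
\begin{equation}\label{eq:order}
 \vartheta(\gamma)\leq\vartheta(\gamma')\quad\Longrightarrow\quad\angle(\gamma,\gamma')\leq\vartheta(\gamma')-\vartheta(\gamma).
\end{equation}
This is clear if one of them is $\eta$, and otherwise follows from Lemma~\ref{lem:angles} applied to $\eta,\gamma,\gamma'$. In particular, distinct geodesics have distinct values of $\vartheta$. It also follows from \eqref{eq:order} that Lemma~\ref{lem:angles} applies to any three distinct geodesics in $Z_0$, listed by increasing $\vartheta$.

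The map $\vartheta:Z_0\to\R/\pi\Z$ is continuous. Away from $\eta$ this holds because the intersections are transversal. To see continuity at $\eta$, fix a geodesic $c$ perpendicular to $\eta$. A geodesic $\gamma\in Z_0$ close to $\eta$ meets $c$ at an almost right angle. The angle sum of the possibly degenerate triangle formed by $\eta$, $c$ and $\gamma$ is at most $\pi$, so $\gamma$ meets $\eta$ at a small angle. Consequently, for every compact interval $I\subset[0,\pi]$ the set
\begin{equation*}
 C(\eta,I):=\{\gamma\in Z_0:\vartheta(\gamma)\in I\}
\end{equation*}
is compact.

\medskip
\noindent{\bf Claim:} {\it $\mu(C(\eta,I))\leq|I|$.}
\medskip

Suppose first that $|I|\leq\delta<\pi/2$ and that $C:=C(\eta,I)$ has at least two elements. Let $\gamma_-$ and $\gamma_+$ be its elements with the smallest and the largest value of $\vartheta$ in $I$. They meet at a point $x$, and $a:=\angle(\gamma_-,\gamma_+)\leq|I|$ by \eqref{eq:order}. Measure directions at $x$ so that $\gamma_-$ has direction $0$ and $\gamma_+$ has direction $a$. We show that
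\begin{equation}\label{eq:contained}
 C\subset\left\{\gamma_x(\alpha,p):\frac\pi2\leq\alpha\leq\frac\pi2+a,\ |p|\leq\frac{\sqrt{2\delta}}\kappa\right\}.
\end{equation}
The geodesics $\gamma_\pm$ lie in this set. For any other $\gamma\in C$ apply Lemma~\ref{lem:angles} to $\gamma_-,\gamma,\gamma_+$. If $\gamma$ passes through $x$ then its direction lies between $0$ and $a$, as required.

Otherwise we obtain a triangle $\Delta$ with angle $\pi-a$ at $x$, whose other two angles add up to at most $a$ and are therefore acute. The perpendicular from $x$ to $\gamma$ thus divides $\Delta$ into two right triangles, each with an acute angle at $x$. The sides of $\Delta$ at $x$ have the directions $a$ and $\pi$, or the opposite ones. A direction between them which forms an acute angle with both lies in $(\pi/2,\pi/2+a)$ modulo $\pi$. This gives the condition on $\alpha$. Furthermore, $\Delta$ contains the sector at $x$ of angle $\pi-a$ and radius $|p|=\dist(x,\gamma)$. Hence
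\begin{equation*}
 \kappa^2\,\frac{(\pi-a)p^2}{2}\leq\kappa^2\area(\Delta)\leq-\int_\Delta K\leq a\leq\delta,
\end{equation*}
which proves \eqref{eq:contained}.

By \eqref{eq:local} we now have $\mu(C(\eta,I))\leq|I|\cosh(b\sqrt{2\delta}/\kappa)$ whenever $|I|\leq\delta$. A general interval can be divided into intervals of length at most $\delta$. Letting $\delta\to0$ proves the claim. The case $I=[0,\pi]$ is \eqref{eq:sharp}.

It remains to discuss equality. Suppose that $\eta_1,\eta_2,\eta_3\in Z_0$ bound a triangle $\Delta$. Put $a_{ij}:=\angle(\eta_i,\eta_j)$ and choose the numbering so that $a_{12}<a_{13}$. If $\gamma\in Z_0$ and $a_{12}<\angle(\eta_1,\gamma)<a_{13}$ then Lemma~\ref{lem:angles}, applied to $\eta_2,\gamma,\eta_3$, gives $\angle(\eta_2,\gamma)\leq a_{23}$. Therefore
\begin{equation*}
 Z_0=C(\eta_1,[0,a_{12}])\cup C(\eta_2,[0,a_{23}])\cup C(\eta_1,[a_{13},\pi]),
\end{equation*}
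and the claim yields
\begin{equation*}
 \mu(Z_0)\leq a_{12}+a_{23}+\pi-a_{13}=\pi+\int_\Delta K<\pi.
\end{equation*}
So in the case of equality no three geodesics of $Z_0$ bound a triangle. Since they intersect pairwise, they all pass through one point $x$. For every $\alpha$ some $\gamma_x(\alpha,p)$ belongs to $Z_0$, and necessarily $p=0$. Hence $Z_0$ consists of all geodesics through $x$.\qed

\section{The filling inequality}\label{sec:filling}

\subsection{Extending signed distance functions}
We use the mean of the two extension formulas of McShane and Whitney.

\begin{lem}\label{lem:extension}
Let $X$ be a pinched surface, $Y$ a metric space, $A\subset Y$ non-empty, and $\varphi:A\to X$ a $1$-Lipschitz map with bounded image. Then there are $1$-Lipschitz functions $\sigma_\gamma:Y\to\R$, $\gamma\in\G^+$, such that
\begin{enumerate}
 \item $\sigma_\gamma=s_\gamma\circ\varphi$ on $A$,
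 \item for every $y\in Y$ the function $\gamma\mapsto\sigma_\gamma(y)$ is admissible, with a constant independent of $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\delta:=\diam\varphi(A)$ and $d':=\min\{d_Y,\delta\}$, and note that $\varphi$ is still $1$-Lipschitz with respect to $d'$. Define
\begin{equation*}
 \sigma_\gamma(y):=\frac12\inf_{z\in A}\big(s_\gamma(\varphi(z))+d'(y,z)\big)+\frac12\sup_{z\in A}\big(s_\gamma(\varphi(z))-d'(y,z)\big).
\end{equation*}
Both the infimum and the supremum are $1$-Lipschitz extensions of $s_\gamma\circ\varphi$, which proves (1).

Replacing $s_\gamma$ by $-s_\gamma$ interchanges the two terms and changes their signs, so $\sigma_{\bar\gamma}=-\sigma_\gamma$. If $B$ denotes the closure of $\varphi(A)$, which is compact, then
\begin{equation*}
 \min_B\,(s_\gamma-s_{\gamma'})\leq\sigma_\gamma(y)-\sigma_{\gamma'}(y)\leq\max_B\,(s_\gamma-s_{\gamma'})
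\end{equation*}
for all $\gamma,\gamma'$. This gives continuity in $\gamma$ and, by \eqref{eq:nested}, property (2) of Definition~\ref{def:admissible}. Property (3) holds with any $o\in B$ and $R=2\delta$.
\end{proof}

The function $(\gamma,y)\mapsto\sigma_\gamma(y)$ is continuous, being continuous in $\gamma$ and $1$-Lipschitz in $y$. This justifies the applications of Fubini's theorem below.

\subsection{Proof of Theorem~\ref{thm:currents}}
We may assume that $A:=\spt\partial T$ is non-empty. Let $\theta$ be the function on $X$ which represents $S$. We will only use that the components $\varphi_i:A\to X_i$ and the Euclidean coordinates of $\varphi$ are $1$-Lipschitz.

Choose closed balls $D_i\subset X_i$ containing the projections of $\varphi(A)$ and of $\spt S$ in their interiors. By Lemma~\ref{lem:pinched} we can replace the metric on $D_i$ by a smaller one, arbitrarily close to it, and extend the result to a pinched surface. The maps $\varphi_i$ remain $1$-Lipschitz and $\mass{S}$ changes by an arbitrarily small amount. We may therefore assume that all $X_i$ are pinched, with a common bound $b$. Denote by $\G_i$ and $\lambda_i$ their spaces of geodesics and Liouville measures. Let $\sigma^i_\gamma$ be the functions provided by Lemma~\ref{lem:extension} for $\varphi_i$, and put
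\begin{equation*}
 Z^i_t(y):=\{\gamma\in\G_i:|\sigma^i_\gamma(y)|\leq t\}.
\end{equation*}

Fix oriented geodesics $\gamma_i$ in $X_i$, $i=1,\dots,r$, and consider the diffeomorphism
\begin{equation*}
 \Phi:=\Phi_{\gamma_1}\times\dots\times\Phi_{\gamma_r}\times\operatorname{id}_{\R^m}:X\to\R^n.
\end{equation*}
The $n$ components of $\Phi\circ\varphi:A\to\R^n$ are $1$-Lipschitz. Extend $s_{\gamma_i}\circ\varphi_i$ to $Y$ by $\sigma^i_{\gamma_i}$, and extend the remaining components in any way as $1$-Lipschitz functions. This defines a map $\Psi:Y\to\R^n$ with
\begin{equation*}
 \partial\Psi_\#T=\Phi_\#\varphi_\#\partial T=\partial\Phi_\#S.
\end{equation*}
A normal $n$-current in $\R^n$ is determined by its boundary, so $\Psi_\#T=\Phi_\#S$.

Let $E\subset\R^n$ be the set where the $r$ coordinates corresponding to the $s_{\gamma_i}$ have absolute value at most $t$. The current $\Phi_\#S$ is given by $\pm\theta\circ\Phi^{-1}$. Hence \eqref{eq:jacobian} and Lemma~\ref{lem:push} yield
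\begin{equation}\label{eq:strip}
 \frac1{\cosh^r(bt)}\int_{\Phi^{-1}(E)}|\theta|\,d\vol\leq\|T\|\big(\{y:\gamma_i\in Z^i_t(y)\text{ for }i=1,\dots,r\}\big).
\end{equation}
Here $\Phi^{-1}(E)$ is the set of $x\in X$ with $|s_{\gamma_i}(x_i)|\leq t$ for all $i$. Neither side of \eqref{eq:strip} depends on the orientations of the $\gamma_i$ or on the choice of the remaining extensions. We integrate with respect to $\lambda_1\times\dots\times\lambda_r$ and use \eqref{eq:point} on the left. The result is
\begin{equation}\label{eq:average}
 \frac{\mass{S}}{\cosh^r(bt)}\leq\int_Y\prod_{i=1}^r\frac{\lambda_i(Z^i_t(y))}{2\pi t}\,d\|T\|(y).
\end{equation}
By Proposition~\ref{prop:density} the integrand is bounded uniformly in $y$ and $t\leq1$, and its upper limit as $t\searrow0$ is at most $1$ for every $y$. Fatou's lemma gives $\mass{S}\leq\mass{T}$.

We turn to the last statement. Let $D\subset X$ be a compact connected domain with smooth boundary and let $N$ satisfy \eqref{eq:filling}. Take $Y=N$ and $A=\partial N$, and let $\varphi$ be the inclusion of $\partial D$ into $X$, which is $1$-Lipschitz. As before we may assume that the factors are pinched. The map $\Psi:N\to\R^n$ agrees with the embedding $\Phi|_D$ on the common boundary. Its degree modulo $2$ at the points of $\Phi(D\setminus\partial D)$ is therefore $1$, and so $\Psi(N)\supset\Phi(D)$. By Hadamard's inequality the Jacobian of $\Psi$ is at most $1$ in absolute value. The area formula now gives \eqref{eq:strip}, with the characteristic function of $D$ in place of $\theta$ and the volume measure of $N$ in place of $\|T\|$. The rest of the argument is unchanged.\qed

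\subsection{Proof of Theorem~\ref{thm:disc}}
The metrics $g_\varepsilon$ of Lemma~\ref{lem:pinched}(1) are smaller than the given one, so $N$ satisfies \eqref{eq:filling} for each of them. By Lemma~\ref{lem:pinched}(2) and Theorem~\ref{thm:currents} we have $\area(N)\geq\area(D,g_\varepsilon)$. The inequality follows by letting $\varepsilon\to0$.

Suppose now that $K<0$ and $\area(N)=\area(D)$. Regard $D$ as a convex subset of a pinched surface $X$, and let $\sigma_\gamma:N\to\R$ be the extensions of $s_\gamma|_{\partial D}$ given by Lemma~\ref{lem:extension}. By \eqref{eq:average} and Fatou's lemma, equality holds in \eqref{eq:sharp} for the function $\gamma\mapsto\sigma_\gamma(y)$ for almost every $y\in N$. For each such $y$ there is thus a point $P(y)\in X$ with
\begin{equation*}
 \sigma_\gamma(y)=0\quad\Longleftrightarrow\quad P(y)\in\gamma.
\end{equation*}
For $y\in\partial N$ the same is true with $P(y)=y$.

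Let $y,y'$ be two points at which $P$ is defined. Put $x:=P(y)$ and write $P(y')=c_\alpha(p)$ with $p\geq0$. Set $\gamma:=\gamma_x(\alpha,0)$ and $\gamma':=\gamma_x(\alpha,p)$, so that $\sigma_\gamma(y)=0=\sigma_{\gamma'}(y')$. By \eqref{eq:parallel} and admissibility,
\begin{equation*}
 d(P(y),P(y'))=p\leq\sigma_\gamma(y)-\sigma_{\gamma'}(y)=\sigma_{\gamma'}(y')-\sigma_{\gamma'}(y)\leq d_N(y,y').
\end{equation*}
Hence $P$ extends to a $1$-Lipschitz map $N\to X$ which is the identity on the boundary. Its image contains $D$, again by the degree modulo $2$. Since the areas agree, $P(N)=D$, the map $P$ preserves the area of every Borel set, and $dP$ is orthogonal almost everywhere.

We conclude as in \cite[Appendix C]{BCG}. A ball of small radius $\varepsilon$ has area $(1+o(1))\pi\varepsilon^2$ if its center is an interior point, and half of this if its center lies on the boundary. If two points had the same image $x$, then two disjoint $\varepsilon$-balls would be mapped into the $\varepsilon$-ball around $x$. This is incompatible with the preservation of area, because boundary points are mapped to boundary points. Thus $P$ is a homeomorphism.

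Next let $y,y'$ lie in a compact subset of the interior of $N$, at a small distance $2\varepsilon$. The open $\varepsilon$-balls around them are disjoint and are mapped into a ball of radius $\varepsilon+d(P(y),P(y'))$. Comparing areas gives $d(P(y),P(y'))\geq(\sqrt2-1-o(1))\varepsilon$. So $P^{-1}$ is locally Lipschitz in the interior of $D$, and its differential is orthogonal almost everywhere. As $D$ is convex, $P^{-1}$ is $1$-Lipschitz, and $P$ is an isometry.\qed

\section{Applications}\label{sec:applications}

We first combine Theorem~\ref{thm:currents} with the equivalence of weak and flat convergence. In the following statement only the boundaries are assumed to converge.

\begin{cor}\label{cor:lsc}
Let $X$ be as in Theorem~\ref{thm:currents}, let $Y$ be a complete metric space containing $X$ isometrically, and let $S\in\intcurr_n(X)$ have compact support. Then
\begin{equation*}
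 \Fillvol_Y(\partial S)=\mass{S}.
\end{equation*}
Moreover, if $T_j\in\intcurr_n(Y)$ are such that $\sup_j\mass{\partial T_j}<\infty$ and $\partial T_j$ converges weakly to $\partial S$, then $\liminf_{j\to\infty}\mass{T_j}\geq\mass{S}$.
\end{cor}

\begin{proof}
The first statement is Theorem~\ref{thm:currents} with $\varphi$ the identity. For the second, embed $Y$ isometrically in a Banach space $V$. By \cite[Theorem 1.4]{We}, if integral cycles of bounded mass in $V$ converge weakly to an integral cycle then the filling volumes of the differences tend to zero. Hence there are $R_j\in\intcurr_n(V)$ with $\partial R_j=\partial S-\partial T_j$ and $\mass{R_j}\to0$. The first statement, applied in $V$, gives $\mass{T_j}+\mass{R_j}\geq\mass{S}$.
\end{proof}

For Theorem~\ref{thm:closed} we need a standard consequence of the specification property of the geodesic flow of a closed negatively curved manifold \cite{Bo}. Every geodesic segment of length $L$ is shadowed by a closed geodesic whose length differs from $L$ by a bounded amount. In terms of the universal cover $X$ and the deck group $\Lambda$, there is $C_0$ such that for all $x,x'\in X$ some $g\in\Lambda$ satisfies
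\begin{equation}\label{eq:closing}
 d(gx,x')\leq C_0\quad\text{and}\quad\ell(g)\geq d(x,x')-C_0,
\end{equation}
where $\ell(g)$ denotes the translation length.

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We may assume that $F$ is smooth and that $k:=|\deg F|\neq0$. Write $M_i=X_i/\Gamma_i$, where $X_i$ is a pinched surface, and put $X:=X_1\times\dots\times X_r$ and $\Gamma:=\Gamma_1\times\dots\times\Gamma_r$. Let $Y\to N$ be the pull-back of the covering $X\to M$ under $F$, and let $\varphi=(\varphi_1,\dots,\varphi_r):Y\to X$ be the $\Gamma$-equivariant lift of $F$. It is a proper map of degree $\pm k$. Since $k\neq0$, the image of $\pi_1(N)$ has finite index in $\Gamma$. Thus $Y$ has finitely many components, each with a stabilizer of finite index.

We first show that there is $C$ such that
\begin{equation}\label{eq:coarse}
 d(\varphi_i(y),\varphi_i(y'))\leq d(y,y')+C
\end{equation}
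for all $i$ and all $y,y'$ in the same component of $Y$. Fix a point $y_0$, and let $\Gamma_0$ be the stabilizer of its component. By cocompactness it is enough to consider $y=y_0$ and $y'=hy_0$ with $h=(h_1,\dots,h_r)\in\Gamma_0$. Let $\Lambda$ be the projection of $\Gamma_0$ to $\Gamma_i$, which has finite index. Choose $g\in\Lambda$ as in \eqref{eq:closing} for $x=\varphi_i(y_0)$ and $x'=h_ix$. Then $h_i^{-1}g$ lies in a finite subset of $\Lambda$ which does not depend on $h$. Lifting this subset to $\Gamma_0$, we find $h'\in\Gamma_0$ with $i$-th component $g$ and $d(h'y_0,hy_0)\leq C_1$, where $C_1$ does not depend on $h$. The assumption on closed curves gives $d(y_0,h'y_0)\geq\ell(g)$. Therefore
\begin{equation*}
 d(y_0,hy_0)\geq\ell(g)-C_1\geq d(x,x')-C_0-C_1,
\end{equation*}
which proves \eqref{eq:coarse}.

Fix $\varepsilon>0$. For a $1$-Lipschitz function $u$ on $X_i$ define
\begin{align*}
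 (E_iu)(y):={}&\frac12\inf_{z}\big(u(\varphi_i(z))+(1+\varepsilon)d(y,z)\big)\\
 &+\frac12\sup_{z}\big(u(\varphi_i(z))-(1+\varepsilon)d(y,z)\big),
\end{align*}
where $z$ runs over the component of $y$. By \eqref{eq:coarse} only the points with $d(y,z)\leq C/\varepsilon$ matter, and $|E_iu-u\circ\varphi_i|\leq C$. The function $E_iu$ is $(1+\varepsilon)$-Lipschitz on each component. The operator $E_i$ is $\Gamma$-equivariant and commutes with adding constants. Exactly as in Lemma~\ref{lem:extension}, the function $\gamma\mapsto(E_is_\gamma)(y)$ is admissible with constant $C$ for every $y$. Denote the corresponding subsets of $\G_i$ by $Z^i_t(y)$.

A unit vector $v_i\in SX_i$ determines an oriented geodesic $\gamma_i$ together with an arclength parameter on it. For $v=(v_1,\dots,v_r)$ consider
\begin{equation*}
 \Psi_v:=(E_1s_{\gamma_1},E_1\tau_{\gamma_1},\dots,E_rs_{\gamma_r},E_r\tau_{\gamma_r}):Y\to\R^{2r}.
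\end{equation*}
This map is at bounded distance from $(\Phi_{\gamma_1}\times\dots\times\Phi_{\gamma_r})\circ\varphi$, so it is proper of degree $\pm k$. Almost every point therefore has at least $k$ preimages. The Jacobian of $\Psi_v$ is at most $(1+\varepsilon)^{2r}$ in absolute value. With $Q:=([-t,t]\times[0,1])^r$ the area formula yields
\begin{equation}\label{eq:closedstrip}
 \vol(\Psi_v^{-1}(Q))\geq k\,(2t)^r(1+\varepsilon)^{-2r}.
\end{equation}

The set of pairs $(v,y)$ with $\Psi_v(y)\in Q$ is $\Gamma$-invariant. We compute the measure of its quotient in two ways. First let $v$ run over a fundamental domain, which has measure $(2\pi)^r\vol(M)$, and use \eqref{eq:closedstrip}. Then let $y$ run over a fundamental domain instead. Moving $v_i$ along $\gamma_i$ shifts $E_i\tau_{\gamma_i}$ at unit speed, and each geodesic has two orientations. So for fixed $y$ the set of $v$ with $\Psi_v(y)\in Q$ has measure $\prod_i2\lambda_i(Z^i_t(y))$. Comparing the two results we obtain
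\begin{equation*}
 \frac{k\,\vol(M)}{(1+\varepsilon)^{2r}}\leq\int_N\prod_{i=1}^r\frac{\lambda_i(Z^i_t(y))}{2\pi t}\,d\vol(y).
\end{equation*}
By Proposition~\ref{prop:density} and Fatou's lemma, the upper limit of the right hand side as $t\searrow0$ is at most $\vol(N)$. Since $\varepsilon$ was arbitrary the theorem follows.
\end{proof}

\end{document}
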